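# Entropy-optimal graphons are stochastic block models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graphon maximizing entropy plus a Lipschitz function of finitely many subgraph densities is a step function. The number of steps is bounded in terms of the subgraphs and the Lipschitz constant. This covers every dense exponential random graph model at every parameter value, and every upper or lower tail problem for a subgraph density in dense $G(n,p)$. It follows that their free energies and rate functions are piecewise analytic. For graphs constrained by the densities of edges and of an arbitrary graph $H$, we prove the conjecture of Kenyon, Radin, Ren and Sadun that the phases form an open dense set.

## 1. Introduction

A graphon is a symmetric measurable function $g:[0,1]^2\to[0,1]$. Fix simple graphs $H_1,\dots,H_k$, and write
$$t(g)=(t(H_1,g),\dots,t(H_k,g)),\qquad S(g)=\iint\eta(g),$$
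where $t(H,g)$ is the homomorphism density and $\eta(x)=-x\log x-(1-x)\log(1-x)$. Let $e(g)=\iint g$. Graphons modulo relabeling form a compact space in the cut metric, on which $t$ is continuous and $S$ is upper semicontinuous [Lo, CV].

A graphon is *$m$-podal* if $[0,1]$ has a partition into at most $m$ blocks such that $g$ is almost everywhere constant on each product of blocks. It is *multipodal*, or a stochastic block model, if it is $m$-podal for some $m$.

Three basic models of dense random graphs are governed by variational problems involving $S$ and $t$: exponential random graphs [CD], $G(n,p)$ conditioned on a large deviation [CV], and uniform graphs with prescribed densities [RS1]. The central structural question, going back to the simulations of Radin, Ren and Sadun [RRS], is whether the optimizers are multipodal. Kenyon, Radin, Ren and Sadun [K2] define a *phase* as a maximal open set of constraint values on which the entropy is analytic. They conjecture that phases form an open dense set.

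### Previous results

- **Exponential models.** Chatterjee and Diaconis [CD] showed that optimizers are constant when all parameters other than the edge parameter are nonnegative, and that they can be nonconstant otherwise. Eldan and Gross [EG] proved approximation results by mixtures of block models.
- **Large deviations.** Lubetzky and Zhao [LZ] determined when the upper-tail optimizer is constant for regular $H$, and asked whether it is otherwise bipodal. Lim, Im, Kim, Nam and Yang [L+] proved this near the nonexceptional points of the symmetry-breaking boundary, and along a curve approaching the exceptional point.
- **Prescribed densities.** Multipodality is known for star constraints [K1] and just above the Erdős–Rényi curve in the edge–$H$ model [K2]. In the edge–triangle model it is known in some further regions near that curve and near the boundary [NRS, RS2]. Multipodality in all edge–triangle phases is listed as open in [DS].

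A recent preprint of Alvarado, Ramon and Wang [ARW] announces multipodality for almost all non-extremal values of analytically independent constraints, by a different method. We do not use it. An almost-everywhere statement does not imply Theorems 1–3 below, because the optimizers there can have densities in a null set.

### Results

Call $g$ **$\Lambda$-optimal** if
$$S(g')\le S(g)+\Lambda\,|t(g')-t(g)|\qquad\text{for every graphon }g'. \tag{1}$$
Every maximizer of $S+\Phi\circ t$ is $\Lambda$-optimal when $\Phi$ is $\Lambda$-Lipschitz.

**Theorem 1.** *For all $H_1,\dots,H_k$ and $\Lambda<\infty$ there are $m<\infty$ and $\delta>0$ such that every $\Lambda$-optimal graphon is $m$-podal, with values in $[\delta,1-\delta]$.*

Call a function *piecewise analytic* if each point of its domain has a neighborhood that splits into finitely many real-analytic submanifolds on which the function is analytic, and if the same holds for its restriction to every line. Such a function has finitely many singularities along each compact segment.

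**Theorem 2 (exponential random graphs).** *For every $\beta\in\mathbb R^k$, every maximizer of $\beta\cdot t(g)+\frac12S(g)$ is multipodal. The number of blocks is locally bounded in $\beta$. The maximum value, which is the limiting free energy, is piecewise analytic on $\mathbb R^k$.*

Let $I_p(g)=-S(g)-e(g)\log p-(1-e(g))\log(1-p)$.

**Theorem 3 (large deviations).** *Let $H$ have at least one edge. For all $(p,\tau)\in(0,1)^2$, every minimizer of $I_p$ subject to $t(H,g)\ge\tau$ is multipodal. The number of blocks is locally bounded in $(p,\tau)$, and the minimum value is piecewise analytic. The same holds for the constraint $t(H,g)\le\tau$.*

By the concentration theorems of [CD, CV], the corresponding random graphs are with high probability close in cut distance to block models with a bounded number of blocks.

For prescribed densities, let $\mathcal R$ be the range of $t$, and let $s(\tau)=\max\{S(g):t(g)=\tau\}$. The union of the phases is the open set $\mathcal P$ of interior points of $\mathcal R$ near which $s$ is analytic. Call $\tau\in\mathcal R$ *calm* if, for some $\Lambda$, we have $s(\tau')\le s(\tau)+\Lambda|\tau'-\tau|$ for all $\tau'\in\mathcal R$.

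**Theorem 4 (prescribed densities).**

*(a) For any $H_1,\dots,H_k$, every entropy maximizer at a calm point is multipodal. The calm points are dense in $\mathcal R$ and include $\mathcal P$, and almost every calm point lies in $\mathcal P$. The number of blocks is locally bounded on $\mathcal P$.*

*(b) In the edge–$H$ model, where $H$ is any graph with a vertex of degree at least two, $\mathcal P$ is open, dense and of full measure in $\mathcal R$.*

*(c) In the edge–triangle model, every point $(\varepsilon,\tau)$ with $\varepsilon^3<\tau<\varepsilon^{3/2}$ is calm.*

Thus all optimizers in all phases of all these models are multipodal. Part (b) is the conjecture of [K2].

Some hypothesis like (1) is necessary, since there are finitely forcible graphons that are not step functions [LS], even real-analytic ones [Z]. The bound $m$ must depend on $\Lambda$, by [RS2].

Our bound on $m$ is not explicit, so the two-block question of [LZ] remains open. We do not prove uniqueness of optimizers, which [RS2] includes in its stricter definition of a phase. We also do not determine the optimizers at points that are not calm.

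### Method

The rows of an optimal graphon solve a Fredholm equation, so locally they lie in finite-dimensional analytic sets. A second variation bounds the kernel $-\log(1-g)$ from above, in the positive semidefinite order. If there were infinitely many rows, this bound would propagate along a complex family of rows and force the complexified graphon to omit the values $0,1,\infty$. Landau's theorem would then produce a function violating the maximum principle.

The use of positivity to continue a Hilbert-space-valued map goes back to Calabi [Ca]. Positivity on the support and analyticity are also used to prove discreteness of energy-minimizing measures; see [B+, X].

## 2. Consequences of optimality

We allow graphons on any standard probability space $(\Omega,\mu)$, since these pull back to $[0,1]$ with the same $S$ and $t$. Write $g_x=g(x,\cdot)$. Hilbert spaces are complex, with inner products linear in the first variable. For Hermitian kernels, $N\preceq N'$ means that $N'-N$ is positive semidefinite.

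Let $\sigma(z)=e^z/(1+e^z)$. This function omits $0$ and $1$, has poles on $\Pi=i\pi(2\mathbb Z+1)$, and is injective and Lipschitz on $|\operatorname{Im}z|\le1$. On that strip, $\log(1+e^z)$ denotes the principal branch.

Let $r=\max_i|V(H_i)|$. Define a continuous polynomial map
$$\Psi:L^2(\mu)\to\mathcal H:=\bigoplus_{A\subseteq[r]}L^2(\mu^r),\qquad \Psi(f)=\Big(\prod_{j\in A}f(x_j)\Big)_{A\subseteq[r]}.$$
It satisfies $\langle\Psi(f),\Psi(f')\rangle=(1+\langle f,f'\rangle)^r$.

Consider a graph $F$ with at most $r$ vertices. Its density with one vertex fixed at $x$ has the form $\langle\Psi(g_x),\xi\rangle$. Its density with two *nonadjacent* vertices fixed at $x,y$ is
$$\int\prod_{j\in A}g_x(x_j)\prod_{j\in A'}g_y(x_j)\;w\,d\mu^r=\langle B_F\Psi(g_x),\Psi(g_y)\rangle. \tag{2}$$
Here $A,A'$ are the neighborhoods of the two roots, and $w$ is the product of $g$ over the remaining edges. The operator $B_F$ multiplies component $A$ by $w$ and moves it to component $A'$, so $\|B_F\|\le1$.

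The gradient of $t(H_i,\cdot)$ is the kernel obtained by summing the rooted densities of $H_i-ab$ over oriented edges $ab$ and dividing by two. So for $\lambda\in\mathbb R^k$, formula (2) gives a real self-adjoint operator $B$ with
$$\lambda\cdot\nabla t(x,y)=\langle B\Psi(g_x),\Psi(g_y)\rangle.$$

From now through Section 4, $g$ is $\Lambda$-optimal. The first lemma is the usual Euler–Lagrange equation; compare [CD, RS2].

**Lemma 5.** *There is $\delta>0$, depending only on $\Lambda$ and the $H_i$, such that $\delta\le g\le1-\delta$ a.e. For some $\lambda$ with $|\lambda|\le\Lambda$,*
$$g=\sigma(L)\ \text{ a.e.},\qquad L(x,y)=\langle B\Psi(g_x),\Psi(g_y)\rangle. \tag{3}$$

*Proof.* We have $|t(g')-t(g)|\le C\|g'-g\|_1$ with $C=\sum_i|E(H_i)|$. Choose $\delta$ with $\eta'(2\delta)>C\Lambda$. If $\{g<\delta\}$ had positive measure, adding $\delta$ on this set would violate (1). The upper bound is symmetric.

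All small bounded symmetric perturbations $h$ are therefore allowed, and (1) gives $|\iint\eta'(g)h|\le\Lambda|\iint h\nabla t|$. Hence $-\eta'(g)=\lambda\cdot\nabla t$ for some $|\lambda|\le\Lambda$, which is (3). ∎

**Lemma 6.** *The graphon $g$ is the pullback of a continuous graphon with pairwise distinct rows, defined on a compact metric space $T$ with a measure of full support.*

*Proof.* Let $T\subset L^2(\mu)$ be the support of the law of $g_x$. For real $f$ put
$$G(f)(y)=\sigma(\langle B\Psi(f),\Psi(g_y)\rangle). \tag{4}$$
The linear map $\xi\mapsto\langle B\xi,\Psi(g_\cdot)\rangle$ is Hilbert–Schmidt. So $G$ is continuous and maps bounded sets to precompact sets. By (3), $G$ fixes every point of the closed bounded set $T$. Hence $T$ is compact.

Give $T$ the law of $g_x$ and the graphon $\sigma(\langle B\Psi(f),\Psi(f')\rangle)$. This graphon pulls back to $g$. Its row at $f$ pulls back to $G(f)=f$, so its rows are distinct. ∎

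We replace $g$ by this graphon on $(T,\mu)$ and form $\Psi$ and $B$ there. By continuity, (3) now holds everywhere. To prove that $g$ is multipodal, we must show that $T$ is finite.

Identify $x\in T$ with $L(x,\cdot)\in E:=C(T,\mathbb C)$, and put
$$K=-\log(1-g)=\log(1+e^L).$$

**Lemma 7.** *There are $C\ge0$ and finitely many functions $\kappa_j$, holomorphic near $T$ in $E$, such that on $T$*
$$K\preceq M,\qquad M(x,y):=C(1+\langle g_x,g_y\rangle)^r+\sum_j\kappa_j(x)\overline{\kappa_j(y)}.$$

*Proof.* For a kernel $N$, write $N[v,v']=\iint N(x,y)v(x)v'(y)$. Let $v$ be real and continuous with $\int v=0$. Vary the measure and the graphon together:
$$\mu_\theta=(1+\theta v)\mu,\qquad g_\theta(x,y)=g(x,y)\big(1-\theta^2v(x)v(y)\big).$$
Since $\eta(g)-g\eta'(g)=K$, the entropy changes by
$$2\theta\iint\eta(g(x,y))v(x)+\theta^2K[v,v]+O(|\theta|^3).$$
In the density of a graph $H$, the second-order terms belonging to edges cancel. The change is
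$$\int\prod_{ab\in E(H)}g(x_a,x_b)\Big(\theta\sum_av(x_a)+\theta^2\sum_{\substack{a<b\\ ab\notin E(H)}}v(x_a)v(x_b)\Big)+O(|\theta|^3).$$
By (2), the coefficient of $\theta^2$ is bounded in absolute value by a constant times
$$\Big\|\int\Psi(g_x)v(x)\,d\mu\Big\|^2=R_0[v,v],\qquad R_0(x,y)=(1+\langle g_x,g_y\rangle)^r.$$

Let $V_0$ consist of those $v$ for which $\int v$ and the first-order change of $t$ both vanish. Adding (1) for $\theta$ and $-\theta$ shows that, for some $C$, the form $N=K-CR_0$ is nonpositive on $V_0$.

The space $V_0$ is defined by finitely many independent conditions $\int v\chi_j=0$, where each $\chi_j(x)$ has the form $\langle\Psi(g_x),\xi_j\rangle$. Choose real continuous $w_j$ with $\int w_i\chi_j=\delta_{ij}$. For arbitrary real continuous $v$, put $v_1=\sum_j(\int v\chi_j)w_j$. Then $v-v_1\in V_0$, so
$$N[v,v]\le2N[v,v_1]-N[v_1,v_1]\le C'\sum_j\Big(\big(\textstyle\int v\chi_j\big)^2+N[v,w_j]^2\Big).$$
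Take the functions $\kappa$ to be $\sqrt{C'}\chi_j$ and $\sqrt{C'}\int N(\cdot,y)w_j(y)\,d\mu(y)$. They extend holomorphically to $U\in E$ near $T$: replace $g_x$ by $\sigma(U)$ and $K(x,\cdot)$ by $\log(1+e^U)$. Finally, continuity and full support turn the integral inequality into $K\preceq M$. ∎

## 3. Tools from complex analysis

A *ball* $\mathbb B$ is the open unit ball of some $\mathbb C^d$ with $d\ge0$. We write $\frac12\mathbb B$ for the *closed* ball of radius $\frac12$, and use the same notation componentwise for disjoint unions. Standard facts about analytic sets can be found in [Ch].

**Lemma 8 (Lyapunov–Schmidt reduction).** *Let $G$ be a holomorphic map from an open subset of a Banach space to that space. Suppose $G(u_*)=u_*$ and $DG(u_*)$ is compact. Then there is a holomorphic embedding $\iota$ of a ball such that $\iota(0)=u_*$ and $\iota(\frac12\mathbb B)$ contains all fixed points sufficiently near $u_*$. It has a continuous affine left inverse, and its image can be placed in any given neighborhood of $u_*$.*

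*Proof.* The operator $I-DG(u_*)$ is Fredholm. Let $Q$ be a bounded projection onto its range. By the implicit function theorem, the solutions of $Q(u-G(u))=0$ near $u_*$ form a holomorphic graph over its finite-dimensional kernel. Restrict this graph to a small ball. ∎

Let $\mathcal D$ be a finite disjoint union of balls, and let $\mathcal B$ be the Hilbert space of square-integrable holomorphic maps $\mathcal D\to\mathbb C^p$. Define $\operatorname{ev}(\zeta,v)\in\mathcal B^*$ by $\varphi\mapsto\sum_av_a\varphi_a(\zeta)$. It depends holomorphically on $(\zeta,v)\in\mathcal D\times\mathbb C^p$.

**Lemma 9.** *(i) If $\mathcal S\subseteq\mathcal B^*$ is a closed subspace, then $\{(\zeta,[v]):\operatorname{ev}(\zeta,v)\in\mathcal S\}$ is an analytic subset of $\mathcal D\times\mathbb P^{p-1}$.*

*(ii) Let $N(\zeta,\zeta')$ be a bounded Hermitian $p\times p$ matrix kernel, holomorphic in $\zeta$ and antiholomorphic in $\zeta'$. There is a bounded Hermitian form $q$ on $\mathcal B^*$ with*
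$$q(\operatorname{ev}(\zeta,v),\operatorname{ev}(\zeta',v'))=\sum_{a,b}v_aN_{ab}(\zeta,\zeta')\overline{v'_b}.$$

*Proof.* The set in (i) is cut out by the equations $\sum_av_a\varphi_a(\zeta)=0$, for $\varphi$ in the annihilator of $\mathcal S$.

For (ii), take an orthonormal basis $(\varphi_i)$ of $\mathcal B$. Since $N$ is square-integrable, $N=\sum n_{ij}\varphi_i\otimes\overline{\varphi_j}$ with $\sum|n_{ij}|^2<\infty$. Put $q(\xi,\xi')=\sum n_{ij}\xi(\varphi_i)\overline{\xi'(\varphi_j)}$. ∎

Ax's theorem [Ax] gives the following. If $d\ge1$ and the holomorphic functions $u_1,\dots,u_d$ on a disc are $\mathbb Q$-linearly independent modulo constants, then $\mathbb C(u_1,\dots,u_d,e^{u_1},\dots,e^{u_d})$ has transcendence degree at least $d+1$ over $\mathbb C$.

**Lemma 10.** *For complex polynomials $P_1,\dots,P_n$, the solutions $a\in\mathbb C^n$ of the system $a_j=\sigma(P_j(a))$, $1\le j\le n$, are isolated.*

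*Proof.* Otherwise there is a nonconstant holomorphic disc of solutions $a(z)$. Put $u_j=P_j(a)$. Reorder so that $u_1,\dots,u_d$ is a maximal subfamily that is $\mathbb Q$-linearly independent modulo constants. Then $d\ge1$.

Every $e^{u_j}$ is algebraic over $\mathbb C(e^{u_1},\dots,e^{u_d})$. Hence so is every $a_j=\sigma(u_j)$, and so is every $u_j=P_j(a)$. This contradicts Ax's theorem. ∎

We also use two classical theorems [He] about holomorphic or antiholomorphic maps $\varphi:\mathbb B\to\mathbb C\setminus\{0,1\}$.

- **Landau.** On $\frac12\mathbb B$, the derivative in any unit direction satisfies $|\varphi'|\le C|\varphi|\,(1+|\log|\varphi||)$, with $C$ absolute.
- **Schottky.** If one value of $\varphi$ on $\frac12\mathbb B$ lies in a given compact subset of $\mathbb C\setminus\{0,1\}$, then all its values on $\frac12\mathbb B$ lie in another such compact set, depending only on the first.

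## 4. The space $T$ is finite

Suppose that $T$ is infinite.

### Step 1. Complexifying $T$

For $U,U'$ in a neighborhood $\mathcal N$ of $T$ in $E$, put
$$L(U,U')=\langle B\Psi(\sigma(U)),\Psi(\sigma(U'))\rangle,\qquad K=\log(1+e^L).$$
Extend $M$ in the same way. These kernels are Hermitian, holomorphic in $U$ and antiholomorphic in $U'$. Take $\mathcal N$ bounded and so small that the kernels are bounded, $|\operatorname{Im}U|<1$, and $|\operatorname{Im}L|<1$.

Each point of $T$ is fixed by the map $U\mapsto L(U,\cdot)|_T$, whose derivative is compact by Arzelà–Ascoli. Lemma 8 and compactness of $T$ give a finite disjoint union of balls $\mathcal D$ and a holomorphic map $\iota:\mathcal D\to\mathcal N$ with $T\subseteq\iota(\frac12\mathcal D)$.

Apply Lemma 9 with $p=1$, taking $\mathcal S$ to be the closed span of the evaluations at points of $\iota^{-1}(T)$. Part (i) gives an analytic set $Z\supseteq\iota^{-1}(T)$. Every bounded holomorphic function vanishing on $\iota^{-1}(T)$ vanishes on $Z$, so the fixed-point equation holds on $\iota(Z)$. By part (ii) and Lemma 7, the form associated with $M-K$ is nonnegative on $\mathcal S$. So $K\preceq M$ on $\iota(Z)$.

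By Hironaka's resolution of singularities [BM], a neighborhood of $Z\cap\frac12\mathcal D$ in $Z$ is the image of a complex manifold under a proper holomorphic map. The components of this manifold may have different dimensions. Cover the compact preimage of $Z\cap\frac12\mathcal D$ by finitely many halves of small coordinate balls.

We obtain a finite disjoint union of balls $W=\bigsqcup W_j$ and a holomorphic map $z\mapsto U_z\in\iota(Z)$. This map extends continuously to the closed balls, and the image of $\frac12W$ contains $T$. Choose a Borel map $\omega:T\to\frac12W$ with $U_{\omega(y)}=y$. Write $f_z=\sigma(U_z)$, and pull $L,K,M$ back to $W$. Then
$$L(z,w)=\langle B\Psi(f_z),\Psi(f_w)\rangle,\qquad f_z(y)=\sigma(L(z,\omega(y))),\qquad K\preceq M. \tag{5}$$

### Step 2. A moving row

Since $T$ is infinite, $z\mapsto f_z$ is nonconstant on some ball $W_0$. Choose a complex disc $D\subseteq W_0$ on which it is nonconstant.

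Call $W_j$ *active* if $L(z,\cdot)$ is nonconstant on $W_j$ for some $z\in D$. Let $W'$ be the union of the active balls. Let $\mathcal A$ be the Banach space of bounded antiholomorphic functions on $W'$. Define
$$J:\mathcal H\to\mathcal A,\qquad (J\xi)(w)=\langle B\xi,\Psi(f_w)\rangle.$$
This operator is compact, again by Arzelà–Ascoli. For $z\in D$ put
$$u_z=J\Psi(f_z)=L(z,\cdot)|_{W'}.$$

Let $\mathcal U_0\subseteq\mathcal A$ be the open set of functions that omit $\Pi$ on $\frac12W'$. For $u\in\mathcal U_0$, let $b(u)\in L^2(\mu)$ equal $\sigma(u\circ\omega)$ on $\omega^{-1}(W')$ and zero elsewhere. The map $b$ is holomorphic. By (5),
$$f_z=b(u_z)+\sum_{j\text{ inactive}}a_j(z)\mathbf 1_{\omega^{-1}(W_j)}, \tag{6}$$
where $a_j(z)$ is the constant value of $\sigma(L(z,\cdot))$ on $W_j$.

If $u_z$ were independent of $z$, then (5) and (6) would give equations $a_j=\sigma(P_j(a))$ with fixed polynomials $P_j$. By Lemma 10, $a(z)$ would be constant, and so would $f_z$. Therefore **$W'$ is nonempty and $z\mapsto u_z$ is nonconstant.**

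### Step 3. An equation for $u_z$ alone

The estimates below control only the active balls, so we eliminate the variables $a_j$.

If $W_0$ is active, let $Q$ be the orthogonal projection onto $\mathcal H_0=\overline{\operatorname{span}}\{\Psi(f_w):w\in W'\}$. Otherwise let $Q$ be the identity. In either case $Q\Psi(f_z)=\Psi(f_z)$ for $z\in D$. Substituting (6) and expanding in monomials gives a finite sum
$$\Psi(f_z)=\sum_\alpha a(z)^\alpha\xi_\alpha(u_z).$$
Each $\xi_\alpha(u)$ is a continuous polynomial in $b(u)$ with values in the range of $Q$. In particular, $u_z$ lies in the span of the vectors $J\xi_\alpha(u_z)$.

Choose $z_0\in D$ where this span has maximal dimension, and a set $I$ of indices giving a basis there. Evaluations on $\frac12W'$ separate the elements of $\mathcal A$. So we can choose points $w_\gamma\in\frac12W'$, $\gamma\in I$, such that
$$\Delta(u)=\det\big[(J\xi_\alpha(u))(w_\gamma)\big]_{\alpha,\gamma\in I}$$
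is nonzero at $u_{z_0}$. Put $\mathcal U=\{u\in\mathcal U_0:\Delta(u)\ne0\}$, and shrink $D$ around $z_0$ so that $u_z\in\mathcal U$. By the identity theorem, this affects neither nonconstancy nor the set of active balls.

For $u\in\mathcal U$, define $c_\alpha(u)$ by solving
$$\sum_{\alpha\in I}c_\alpha(u)\,(J\xi_\alpha(u))(w_\gamma)=u(w_\gamma)\qquad(\gamma\in I).$$
Set
$$\Xi(u)=\sum_{\alpha\in I}c_\alpha(u)\xi_\alpha(u),\qquad Y=\{u\in\mathcal U:u=J\Xi(u)\}.$$
The map $\Xi$ is holomorphic. By maximality of the dimension, the vectors $J\xi_\alpha(u_z)$, $\alpha\in I$, remain a basis of the span for every $z\in D$. Hence $u_z\in Y$.

We also need a Hermitian kernel $\widetilde L$ on $\mathcal U$, holomorphic in its first variable, such that
$$\widetilde L(u_z,u_{z'})=L(z,z')\qquad(z,z'\in D). \tag{7}$$

- If $W_0$ is active, put $\widetilde L(u,u')=\langle B\Xi(u),\Xi(u')\rangle$. Both $\Xi(u_z)$ and $\Psi(f_z)$ lie in $\mathcal H_0$. Their difference $d$ satisfies $Jd=0$, that is, $Bd\perp\mathcal H_0$. Since $B$ is self-adjoint, (7) follows.
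- If $W_0$ is inactive, then $L$ is independent of its second variable on $D\times D$. Being Hermitian, it is a real constant there. Let $\widetilde L$ be this constant.

### Step 4. Good discs

Put $R(u,u')=(1+\langle b(u),b(u')\rangle)^r$. Let $a_z$ denote the sum over inactive balls in (6). It lies in a fixed finite-dimensional space, and its support is disjoint from that of $b(u)$. On $D$ we have
$$1+\langle f_z,f_{z'}\rangle\preceq(1+\langle a_z,a_{z'}\rangle)(1+\langle b(u_z),b(u_{z'})\rangle),\qquad 1\preceq R.$$
The Schur product theorem now gives
$$2M(z,z')\preceq\langle A_z,A_{z'}\rangle R(u_z,u_{z'}),$$
where $A_z=\sqrt2\big(\sqrt C(1\oplus a_z)^{\otimes r},(\kappa_j(U_z))_j\big)$ is a holomorphic map into some $\mathbb C^n$.

Let $N=2M-K$. Since $M\succeq0$ and $K\preceq M$, we have $-N\preceq K\preceq N$ on $W$. Therefore, for all finite families $z_i\in D$, $\nu_i\in\mathbb C$, and all $w\in W$,
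$$\Big|\sum_i\nu_iK(z_i,w)\Big|^2\le N(w,w)\sum_{i,j}\nu_i\overline{\nu_j}N(z_i,z_j).$$
Put $\ell_z=K(z,\cdot)|_{W'}\in\mathcal A$ and $C_0=\sup_wN(w,w)$. Using (7), we obtain
$$e^{\ell_z}=1+e^{u_z}\ \text{ on }W',\qquad |\operatorname{Im}\widetilde L(u_z,u_{z'})|<1, \tag{8}$$
and
$$\Big\|\sum_i\nu_i\ell_{z_i}\Big\|_\infty^2\le C_0\sum_{i,j}\nu_i\overline{\nu_j}\Big[\langle A_{z_i},A_{z_j}\rangle R(u_{z_i},u_{z_j})-\log\big(1+e^{\widetilde L(u_{z_i},u_{z_j})}\big)\Big]. \tag{9}$$

A **good disc** is any holomorphic map $z\mapsto(u_z,\ell_z,A_z)$ from a disc to $\mathcal A\times\mathcal A\times\mathbb C^n$ such that $u_z\in Y$, the map $z\mapsto u_z$ is nonconstant, and (8) and (9) hold. Let $\mathcal G$ be the set of all points $u_z$ on all good discs. Let $\overline{\mathcal G}\subseteq Y$ be its closure in $\mathcal U$.

We have shown that $\mathcal G$ is nonempty. By (8), **every $u\in\mathcal G$ omits $\Pi$ on all of $W'$.**

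Call $u_*\in\overline{\mathcal G}$ a *peak point* if some function $h$, holomorphic near $u_*$, satisfies $|h(u)|<|h(u_*)|$ for all $u\in\overline{\mathcal G}\setminus\{u_*\}$ near $u_*$. The next two steps give the contradiction.

### Step 5. There is no peak point

Suppose $u_*$ is a peak point, with function $h$. Apply Lemma 8 to $J\Xi$ at $u_*$, obtaining $\iota:\mathbb B\to\mathcal U$. Take its image inside the neighborhood on which $h$ peaks.

The number $\widetilde L(u_*,u_*)$ is **real**, because $\widetilde L$ is Hermitian. We may therefore take the image so small that $|\operatorname{Im}\widetilde L|<1$ on $\iota(\mathbb B)^2$, and that $R$ and $\widetilde K=\log(1+e^{\widetilde L})$ are bounded there. We may also assume that $\iota$ and $\Xi\circ\iota$ are bounded, and that $1+e^{\iota(\zeta)(w)}$ has a bounded continuous logarithm $\ell^0(\zeta,w)$ on $\mathbb B\times\frac12W'$.

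Let $u\in\mathcal G$ be close to $u_*$. Take a good disc through $u$, and shrink it so that $u_z=\iota(\zeta_z)$, with $\zeta_z$ holomorphic and $|\zeta_z|<\frac12$. Adjust $\ell^0$ by a constant in $2\pi i\mathbb Z$ on each component, so that $\ell_z(w)=\ell^0(\zeta_z,w)$ for $w\in\frac12W'$. We will extend this disc to a family of good points reaching $|\zeta|=\frac12$.

Use Lemma 9 on $\mathbb B$, with $p=n+1$ and the matrix kernel $\operatorname{diag}(-\widetilde K,R,\dots,R)$. Let $q$ be the resulting form. Let $\mathcal S$ be the closed span of the functionals $\operatorname{ev}(\zeta_z,(1,A_z))$. By (9), the assignment $\operatorname{ev}(\zeta_z,(1,A_z))\mapsto\ell_z$ extends to a well-defined bounded linear map
$$\Gamma:\mathcal S\to\mathcal A,\qquad\|\Gamma\xi\|_\infty^2\le C_0\,q(\xi,\xi). \tag{10}$$

Let $X\subseteq\mathbb B\times\mathbb P^n$ be the analytic set associated with $\mathcal S$. Suppose $(\zeta,[1:A])\in X$, and put $\ell=\Gamma\operatorname{ev}(\zeta,(1,A))$. We claim that
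$$\iota(\zeta)\in Y,\qquad e^\ell=1+e^{\iota(\zeta)}\ \text{ on }W'. \tag{11}$$

For the first assertion, fix $w\in W'$ and let $\varphi(\zeta')=(\iota(\zeta')-J\Xi(\iota(\zeta')))(w)$. Every generator of $\mathcal S$ annihilates $(\varphi,0,\dots,0)$. Hence so does $\operatorname{ev}(\zeta,(1,A))$, and $\varphi(\zeta)=0$.

For the second, fix $w\in\frac12W'$. The identity
$$(\Gamma\xi)(w)=\xi\big((\ell^0(\cdot,w),0,\dots,0)\big)$$
holds on the generators, hence on $\mathcal S$. So $\ell=\ell^0(\zeta,\cdot)$ on $\frac12W'$. The identity theorem now gives (11) on $W'$.

By (10) and (11), every holomorphic disc in $X\cap\{v_0\ne0\}$ on which $\zeta$ is nonconstant gives a good disc. Here $v_0$ is the first homogeneous coordinate.

Let $V$ be an irreducible component of $X$ containing the disc $z\mapsto(\zeta_z,[1:A_z])$. Its regular locus is connected, and $\zeta$ is nonconstant on it. So each regular point with $v_0\ne0$ lies on a disc of the kind just described. These points are dense in $V$. Consequently $\iota(\zeta)\in\overline{\mathcal G}$ at every point of $V$.

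The set $V\cap\{|\zeta|\le\frac12\}$ is compact. It meets $|\zeta|=\frac12$, since otherwise the connected set $V$ would be compact and $\zeta$ would be constant on it. The maximum principle on $V$ gives
$$|h(u)|\le\max\big\{|h(\iota(\zeta))|:\ |\zeta|=\tfrac12,\ \iota(\zeta)\in\overline{\mathcal G}\big\}.$$
The right side is a maximum over a compact set that does not depend on $u$, and it is strictly less than $|h(u_*)|$. Letting $u\to u_*$ gives a contradiction.

### Step 6. There is a peak point

For each active ball $W_j$, choose $p_j\in\frac12W_j$ and a unit direction. Write $\partial_ju$ for the derivative of $u$ at $p_j$ in that direction. Since $W_j$ is active, we can make these choices so that $z\mapsto\partial_ju_z$ is not identically zero on the original disc $D$. Define holomorphic functions on $\mathcal U$ by
$$F_j(u)=(\partial_ju)^3\,\sigma'(u(p_j)),\qquad F=\prod_{j\text{ active}}F_j.$$
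Since $\sigma'$ has no zeros, there is $u^\circ\in\mathcal G$ with $F(u^\circ)\ne0$.

For $u\in\mathcal G$, the function $\varphi=\sigma(u)$ maps $W_j$ into $\mathbb C\setminus\{0,1\}$. As $\sigma'=\sigma(1-\sigma)$,
$$F_j(u)=\frac{(\varphi')^3}{\varphi^2(1-\varphi)^2}\quad\text{evaluated at }p_j.$$
Apply Landau's inequality to $\varphi$ and to $1-\varphi$. It shows that $F_j$ is bounded on $\mathcal G$, and that $F_j(u)\to0$ uniformly as $\varphi(p_j)$ approaches $0$, $1$ or $\infty$.

Put $\rho=|F(u^\circ)|/2$ and $\mathcal C=\{u\in\overline{\mathcal G}:|F(u)|\ge\rho\}$. For good points with $|F|\ge\rho/2$, each $\varphi(p_j)$ lies in a fixed compact subset of $\mathbb C\setminus\{0,1\}$. By Schottky's theorem, the same is true of all values of $\varphi$ on $\frac12W'$. Note that $e^u=\varphi/(1-\varphi)$. Passing to limits, we find that uniformly for $u\in\mathcal C$:

- on $\frac12W'$, $\operatorname{Re}u$ is bounded and $u$ is bounded away from $\Pi$;
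- $b(u)$, all the $\xi_\alpha(u)$, and $\Delta(u)$ are bounded.

Choose $C_1$ so that $\operatorname{Re}u+C_1\ge1$ on $\frac12W'$ for all $u\in\mathcal C$. The function
$$h_0(u)=\Delta(u)\prod_{\gamma\in I}(u(w_\gamma)+C_1)^{-1}$$
is holomorphic near $\mathcal C$ and bounded on $\mathcal C$.

For each $c>0$, the set $\mathcal C\cap\{|h_0|\ge c\}$ is compact. Indeed, on this set $|\Delta|\ge c$ and the numbers $u(w_\gamma)$ are bounded. By Cramer's rule, $\Xi(u)$ is bounded. Since $u=J\Xi(u)$ and $J$ is compact, the set is precompact in $\mathcal A$. The bounds above keep its limit points in $\mathcal U$, so it is closed.

Put $h_1=F^dh_0$ and $c_1=|h_1(u^\circ)|/2>0$. Choose the integer $d$ so large that $|h_1|<c_1$ on $\mathcal C\cap\{|F|=\rho\}$. Since $F$ is bounded,
$$\mathcal K=\mathcal C\cap\{|h_1|\ge c_1\}$$
is compact. It contains $u^\circ$, and $|F|>\rho$ on it.

Let $\|\cdot\|_2$ be the norm of $L^2(W')$ for Lebesgue measure. Choose $\epsilon>0$ with $\epsilon\|u\|_2^2<\log2$ on $\mathcal K$. Let $u_*$ maximize $|h_1(u)|e^{\epsilon\|u\|_2^2}$ on $\mathcal K$. Comparison with $u^\circ$ gives $|h_1(u_*)|>c_1$, so $\mathcal K$ is a neighborhood of $u_*$ in $\overline{\mathcal G}$. The holomorphic function $h(u)=h_1(u)e^{2\epsilon\langle u,u_*\rangle}$ satisfies
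$$|h(u)|\le|h(u_*)|\,e^{-\epsilon\|u-u_*\|_2^2}\qquad(u\in\mathcal K).$$
So $u_*$ is a peak point, contradicting Step 5.

Hence $T$ is finite, and **every $\Lambda$-optimal graphon is multipodal.**

## 5. A uniform bound on the number of blocks

We return to graphons on $[0,1]$.

**Lemma 11.** *Suppose $g_n\to g$ in cut norm, $S(g_n)\to S(g)$, and $g$ is bounded away from $0$ and $1$. Then $g_n\to g$ in $L^2$.*

*Proof.* Since $\eta''\le-4$,
$$2\|g_n-g\|_2^2\le S(g)-S(g_n)+\iint\eta'(g)(g_n-g).$$
Cut-norm convergence of graphons implies weak convergence in $L^2$, so the right side tends to zero. ∎

*Proof of Theorem 1.* Suppose that $g_n$ is $\Lambda$-optimal and has $m_n\to\infty$ distinct rows, each on a block of positive measure. Pass to a subsequence and relabel, so that $g_n\to g$ in cut norm and the multipliers of Lemma 5 converge, say $\lambda_n\to\lambda$.

By upper semicontinuity, $g$ is $\Lambda$-optimal, hence multipodal. Applying (1) to $g_n$ with competitor $g$ gives $S(g_n)\to S(g)$. So $g_n\to g$ in $L^2$.

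Let $B_n,B$ be the operators associated with $(g_n,\lambda_n)$ and $(g,\lambda)$. Write the maps (4) as $G_n=\sigma\circ P_n$ and $G=\sigma\circ P$, where
$$P_n(f)(y)=\langle\Psi(f),B_n\Psi((g_n)_y)\rangle.$$
By (2), each component of $B_n\Psi((g_n)_y)$ is a linear combination of products of values of $g_n$, with coefficients linear in $\lambda_n$. It follows that on bounded subsets of $L^2$, the $P_n$ are uniformly Lipschitz into $L^\infty$ and converge uniformly to $P$ in $L^2$ norm.

Let $\mathcal Q\subset L^2$ be the set of $[0,1]$-valued functions. On a sufficiently small uniform complex neighborhood $\mathcal T$ of $\mathcal Q$, we have $|\operatorname{Im}P_n|\le1$ for all $n$. So the maps $G_n:\mathcal T\to L^2$ are holomorphic and converge uniformly to $G$.

The map $G$ takes values in the finite-dimensional space $V$ of functions constant on the blocks of $g$. Its fixed points are isolated by Lemma 10, so only finitely many lie in $\mathcal Q$. The rows of $g_n$ are fixed points of $G_n$ in $\mathcal Q$. By uniform convergence and $\dim V<\infty$, they approach this finite set as $n\to\infty$. It therefore suffices to bound the number of fixed points of $G_n$ near one fixed point $f_*$ of $G$.

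Write $f=v+v'\in V\oplus V^\perp$, and work in a small product of closed balls about $f_*$. The $V^\perp$-component of $G_n$ tends uniformly to zero. So does its derivative, by Cauchy's estimates. For large $n$, the contraction principle solves the $V^\perp$-component of $f=G_n(f)$ uniquely as $v'=\psi_n(v)$. The maps $\psi_n$ are holomorphic and tend uniformly to zero.

The remaining equation is
$$v-\operatorname{proj}_VG_n(v+\psi_n(v))=0.$$
Its left side converges uniformly to $v-G(v)$, whose only zero in the ball is $f_*$. By Rouché's theorem in several variables, for large $n$ the number of solutions is at most the finite multiplicity of this zero. This contradicts $m_n\to\infty$. Together with Lemma 5, it proves Theorem 1. ∎

## 6. Applications

We use the following consequence of o-minimality. The real exponential field is o-minimal [W], and functions definable in it admit finite analytic cell decompositions [DM]. For fixed $m$, the densities and entropy of an $m$-podal graphon are definable functions of its block sizes and values. The optimal value over $m$-podal graphons in each of our problems is therefore a definable function of the parameters.

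Consequently, **wherever the number of blocks of the optimizers is locally bounded, the optimal value is piecewise analytic.**

### Proof of Theorem 2

Every maximizer is $2|\beta|$-optimal. Apply Theorem 1 and the preceding observation. ∎

### Proof of Theorem 3

Let $g$ be a minimizer. It suffices to prove, with $C$ locally uniform in $(p,\tau)$, that
$$I_p(g)\le I_p(g')+C|t(H,g')-t(H,g)|\quad\text{for all }g'. \tag{12}$$
Indeed, (12) implies (1) for the pair $(K_2,H)$.

If $g'$ is feasible, (12) is immediate. Otherwise $g'$ violates the constraint by some amount $d\le|t(H,g')-t(H,g)|$. Since $I_p$ is bounded, we may assume that $d$ is small. We make $g'$ feasible at cost $O(d)$.

For the lower tail, use $(1-d/\tau)g'$. It is feasible, and by convexity $I_p$ increases by $O(d)$ at most.

For the upper tail, add a block of mass $\theta$ joined to everything, and rescale the old vertices to total mass $1-\theta$. This changes $I_p$ by $O(\theta)$. Write $v=|V(H)|$ and $\tau'=t(H,g')$. The Loomis–Whitney inequality, applied to sets of homomorphisms and passed to the graphon limit, gives
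$$(\tau')^{v-1}\le\prod_{a\in V(H)}t(H-a,g').$$
By the arithmetic–geometric mean inequality, the $H$-density increases by
$$\theta\sum_a\big(t(H-a,g')-\tau'\big)+O(\theta^2)\ge v\theta\big((\tau')^{1-1/v}-\tau'\big)-O(\theta^2).$$
The coefficient of $\theta$ is bounded below by a positive constant for $\tau'$ near $\tau\in(0,1)$. So some $\theta=O(d)$ restores feasibility. ∎

### Proof of Theorem 4(a)

A maximizer at a calm point satisfies (1), so it is multipodal.

For $\tau_0\in\mathcal R$, the upper semicontinuous function $s(\tau)-\Lambda|\tau-\tau_0|$ attains its maximum. A maximum point is calm and lies within $(\log2)/\Lambda$ of $\tau_0$. So calm points are dense.

Let $\mathcal L\supseteq\mathcal P$ be the open set of interior points near which $s$ is Lipschitz. Since $s$ is bounded, these points are calm with locally uniform $\Lambda$. The number of blocks is therefore locally bounded on $\mathcal L$, and $s$ is piecewise analytic there. So $\mathcal L\setminus\mathcal P$ is null and nowhere dense.

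For each $m$, restrict $t$ to the manifold of parameters of graphons with $m$ blocks of positive size and values in $(0,1)$. Let $\mathcal E$ be the union over $m$ of the sets of critical values. By Sard's theorem, $\mathcal E$ is null. It remains to prove that
$$\text{every calm }\tau\notin\mathcal E\text{ lies in }\mathcal L. \tag{13}$$

Every maximizer at such a $\tau$ is multipodal with values in $(0,1)$, and $t$ is a submersion at its parameters. So $\tau$ is an interior point and $s$ is lower semicontinuous at $\tau$. Hence $s$ is continuous at $\tau$.

Suppose $\tau\notin\mathcal L$. Then there are $\tau_n,\tau_n'\to\tau$ with
$$s(\tau_n)-s(\tau_n')>n|\tau_n-\tau_n'|.$$
Let $g_n$ be maximizers at $\tau_n$. After passing to a subsequence and relabeling, they converge in cut norm to a maximizer $g$ at $\tau$. By Lemma 11 they converge in $L^2$.

For $\theta\in\mathbb R^k$ small, let $g^\theta$ be the graphon $g+g(1-g)\sum\theta_ih_i$ with vertex measure $(1+\sum\theta_iv_i)\,dx$. By the submersion property, we can choose symmetric step functions $h_i$ and mean-zero step functions $v_i$ so that $\theta\mapsto t(g^\theta)$ has invertible derivative at $0$.

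Define $g_n^\theta$ with the same $h_i$ and $v_i$. The polynomial maps $\theta\mapsto t(g_n^\theta)$ converge coefficientwise to $\theta\mapsto t(g^\theta)$. The inverse function theorem gives $\theta_n=O(|\tau_n-\tau_n'|)$ with $t(g_n^{\theta_n})=\tau_n'$.

Since $x(1-x)\eta'(x)$ is bounded, $S(g_n^\theta)$ is Lipschitz in small $\theta$, uniformly in $n$. Hence $s(\tau_n')\ge s(\tau_n)-O(|\tau_n-\tau_n'|)$. This contradiction proves (13). ∎

### Proof of Theorem 4(b)

Fix an edge density $\varepsilon\in(0,1)$. Mixing a graphon of edge density $\varepsilon$ with the constant $\varepsilon$ does not decrease its entropy. It also moves its $H$-density continuously to $\varepsilon^{|E(H)|}$. So the section $\mathcal R_\varepsilon$ is an interval, and $s(\varepsilon,\cdot)$ is monotone on each side of $\varepsilon^{|E(H)|}$; compare [RS2].

This interval is nondegenerate. A clique of mass $\sqrt\varepsilon$ has $H$-density $\varepsilon^{v'/2}$, where $v'<2|E(H)|$ is the number of non-isolated vertices of $H$.

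By monotonicity, $s(\varepsilon,\cdot)$ is differentiable at almost every $\tau\in\mathcal R_\varepsilon$. At such a point, since $s$ is bounded, there is $\Lambda$ with
$$s(\varepsilon,\tau')\le s(\varepsilon,\tau)+\Lambda|\tau'-\tau|\qquad(\tau'\in\mathcal R_\varepsilon). \tag{14}$$

Inequality (14) implies that $(\varepsilon,\tau)$ is calm. Indeed, a graphon of edge density $\varepsilon'$ can be brought to edge density $\varepsilon$ by mixing it with $0$ or $1$, with weight $O(|\varepsilon'-\varepsilon|)$. This changes its $H$-density by $O(|\varepsilon'-\varepsilon|)$. By concavity, it lowers its entropy by at most $O(|\varepsilon'-\varepsilon|)$.

The edge density is a submersion on each manifold of block parameters. Applying Sard's theorem to $t(H,\cdot)$ on the level sets $e=\varepsilon$ shows that the section of $\mathcal E$ at $\varepsilon$ is null.

By (13), for every $\varepsilon\in(0,1)$, almost every point of $\{\varepsilon\}\times\mathcal R_\varepsilon$ lies in $\mathcal L$. So $\mathcal L$ is dense and has full measure in $\mathcal R$. Since $\mathcal L\setminus\mathcal P$ is null and nowhere dense, the same holds for $\mathcal P$. ∎

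### Proof of Theorem 4(c)

Mixing the clique graphon with the constant $\varepsilon$ shows that $s(\varepsilon,\tau)>0$. Suppose (14) fails for every $\Lambda$. By monotonicity, there are $\tau_n\uparrow\tau$ with
$$s(\varepsilon,\tau_n)-s(\varepsilon,\tau)>n(\tau-\tau_n). \tag{15}$$
After passing to a subsequence and relabeling, maximizers $g_n$ at $(\varepsilon,\tau_n)$ converge in cut norm to a graphon $g$ with $S(g)>0$. Write $g[f]=\iint g(y,y')f(y)f(y')$.

We use the row replacements of [RS2]. Remove mass $\theta$ uniformly from a set $A$ of positive measure. Add a new block of mass $\theta$, joined to the old vertices by a function $f:[0,1]\to[0,1]$. The entropy changes by $O(\theta)$. The derivative of the edge and triangle densities at $\theta=0$ is
$$\frac1{|A|}\int_A\Big(2\textstyle\int(f-g_x),\ 3\big(g[f]-g[g_x]\big)\Big)\,dx.$$
Performing several such moves together realizes any vector in the convex cone generated by these derivatives.

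This cone does not contain $(0,1)$. If it did, we could apply the corresponding moves to $g_n$ with $\theta=2(\tau-\tau_n)$. By cut-norm convergence, the densities would change by $\theta(0,1)+o(\theta)$. After restoring the edge density as in part (b), we would have triangle density at least $\tau$, with entropy loss $O(\theta)$. This contradicts (15) and monotonicity.

Taking $f=0$ and $f=1$ shows that the cone contains vectors with first coordinate of either sign. By separation, there is therefore $\lambda\in\mathbb R$ such that almost every row $g_x$ maximizes $g[f]-2\lambda\int f$ over all $[0,1]$-valued $f$. The first-order conditions give, almost everywhere,
$$\langle g_x,g_y\rangle=\lambda\ \text{ if }0<g(x,y)<1,\qquad\langle g_x,g_y\rangle\le\lambda\ \text{ if }g(x,y)=0.$$

Let $N_x=\{y:0<g(x,y)<1\}$. The second-order condition in the direction $g_x(1-g_x)$ gives $g[g_x(1-g_x)]\le0$. So $g=0$ a.e. on $N_x^2$. For almost every $x$, it follows that $\langle g_y,g_{y'}\rangle\le\lambda$ a.e. on $N_x^2$. By continuity, this inequality holds on the support of the law of $g_y$, $y\in N_x$. In particular, $\|g_y\|_2^2\le\lambda$ for almost every $y\in N_x$.

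By symmetry, almost every pair with $0<g(x,y)<1$ satisfies
$$\|g_x\|_2^2\le\lambda,\qquad\|g_y\|_2^2\le\lambda,\qquad\langle g_x,g_y\rangle=\lambda,$$
and hence $g_x=g_y$. Thus, for almost every $x$, we have $g>0$ a.e. on $N_x^2$. Since also $g=0$ a.e. there, $N_x$ is null. So $g$ takes only the values $0$ and $1$, contradicting $S(g)>0$. ∎
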